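\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Maps}{\operatorname{Maps}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Mob}{\text{\upshape M\"ob}}
\newcommand{\Dev}{\operatorname{Dev}}

\begin{document}

\title{Homotopy actions of finite $p$-groups on three-manifolds}
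\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every homotopy coherent action of a finite $p$-group on a closed orientable three-manifold is homotopic to a smooth action.
\end{abstract}

\section{Introduction}

Every finite group of mapping classes of a closed surface is induced by a finite group of diffeomorphisms \cite{kerckhoff}.
For three-manifolds this fails: Raymond--Scott \cite{raymondscott} found Seifert fibered counterexamples, and Chen--Tshishiku \cite{chentshishiku} showed that groups of twists along two-spheres are almost never induced by group actions.
The Nielsen realization problem asks which finite groups of mapping classes do lift.

One necessary condition is homotopy theoretic.
An action of $G$ on $M$ gives a bundle $EG\times_GM$ over $BG$, so there must at least be some bundle over $BG$ with the prescribed monodromy.
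Following Pardon \cite[\S 2.2]{pardon}, we call a smooth $M$-bundle over $BG$ with marked fiber, or equivalently a based map $BG\to B\Diff(M)$, a \emph{homotopy action}.
His proof that continuous actions on three-manifolds are uniform limits of smooth ones rests on deforming homotopy actions into smooth actions, which he does for irreducible compact submanifolds of $\RR^3$.
Here we do so on all closed orientable three-manifolds, for groups of prime power order.

\begin{theorem}\label{main}
Let $M$ be a closed orientable three-manifold, and let $P$ be a finite $p$-group.
Every homotopy action of $P$ on $M$ is homotopic to a smooth action.
That is, every map $BP\to B\Diff(M)$ is homotopic to $B\varphi$ for some homomorphism $\varphi:P\to\Diff(M)$.
\end{theorem}

For $p$-groups, the Nielsen realization problem thus has no obstruction beyond the homotopy theoretic one.

\begin{corollary}\label{nielsen}
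A finite $p$-subgroup $P\leq\pi_0\Diff(M)$ lifts to $\Diff(M)$ if and only if the map $BP\to B\pi_0\Diff(M)$ lifts to $B\Diff(M)$.
\end{corollary}

The theorem can also be read backwards, to rule out bundles by ruling out symmetries.

\begin{corollary}\label{bundles}
Let $M$ be a closed connected orientable three-manifold.
\begin{enumerate}
\item $M$ has no diffeomorphism of order $p$ if and only if every $M$-bundle over $B\ZZ/p$ is trivial.
\item Let $T\leq\pi_0\Diff(M)$ be a nontrivial subgroup of the group generated by sphere twists.
Unless $T$ is cyclic and $M$ is a connected sum of lens spaces and copies of $S^1\times S^2$, no $M$-bundle over $BT$ has this inclusion as its monodromy.
In particular, $B\Diff(M)\to B\pi_0\Diff(M)$ then has no section.
\end{enumerate}
\end{corollary}

\begin{remark}
The restriction to $p$-groups cannot be dropped, even for abelian groups acting on $S^3$.
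Let $A=(\ZZ/2)^2\to SO(4)$ be the regular representation, and let $C=\ZZ/3\to SO(4)$ be nontrivial.
The inclusion $BA\vee BC\subseteq BA\times BC$ is a homology isomorphism and $BSO(4)$ is simply connected, so the two classifying maps extend to $B(A\times C)$.
Suppose the resulting homotopy action on $S^3$ were homotopic to a smooth action.
By Dinkelbach--Leeb \cite{dinkelbachleeb} we could take that action to be orthogonal, and by Theorems \ref{dz} and \ref{smale} below its restrictions to $A$ and $C$ would be conjugate to the given ones.
But the centralizer of $A$ in $O(4)$ is $(\ZZ/2)^4$, which has no element of order three.
\end{remark}

For prime manifolds, Theorem \ref{main} can be assembled from known results (\S\ref{secprime}), so its content lies in the case of connected sums.
The model for the statement is the theorem of Dwyer--Zabrodsky \cite{dwyerzabrodsky}, in which $\Diff(M)$ is replaced by a compact Lie group.
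The study of diffeomorphisms of a connected sum in terms of its summands goes back to C\'esar de S\'a--Rourke \cite{cesarrourke} and Hendriks--Laudenbach \cite{hendrikslaudenbach}.
The closest earlier work is that of Boyd--Bregman--Steinebrunner.
They proved that a certain space of sphere systems in $M$ is contractible \cite{bbs}, and we rely on this.
Following a proposal of Hatcher, they also constructed a fibration $B\Diff(M)\to B\Diff(N)$, where $N$ is the disjoint union of the irreducible summands of $M$, and showed that its fiber is homotopy finite when $N\ne\varnothing$ \cite{bbsprime}.
See \cite{survey} for further background.

We now outline the proof for a connected sum with $N\ne\varnothing$.
A homotopy action on $M$ induces one on $N$, which we may take to be a smooth action.
What remains is a homotopy fixed point of $P$ on the fiber of $B\Diff(M)\to B\Diff(N)$, and we would like to make it a true fixed point by using the Sullivan conjecture.
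Knowing the homotopy type of the fiber is not enough for this: $EP$ is contractible and has homotopy fixed points, but no fixed points.
We need a model $Z$ of the fiber on which $P$ really acts, which is finite-dimensional \emph{as a $P$-space}, and whose fixed points are smooth actions on $M$.

Constructing $Z$ is the main task (\S\ref{secspace}).
A point of $Z$ is a recipe for building $M$ by removing balls from $N$ and from some copies of $S^3$ and then gluing in pairs.
Such recipes have to be related by the operation of absorbing a copy of $S^3$ into a neighbor.
We require the balls in each $S^3$ to be round, as in the conformal connected sum of Kulkarni \cite{kulkarni}.
Absorption is then canonical and strictly associative, so it commutes with every symmetry.
When $N=\varnothing$, the manifolds we build are conformally flat, and their developing maps take over the role of $N$.

\begin{remark}
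Theorem \ref{main} is only an existence statement: we do not show that $\varphi$ is unique up to conjugacy.
It also gives no metric control, so it does not contain the approximation theorem of \cite{pardon} and says nothing new about wild actions.
\end{remark}

\begin{convention}
Actions are not required to be faithful or to preserve orientation.
Spaces of smooth maps carry the $C^\infty$ topology.
An \emph{equivalence} is a weak homotopy equivalence, and \emph{contractible} means weakly contractible.
The prime $p$ is fixed, and $P$ always denotes a finite $p$-group.
\end{convention}

\section{Homotopy fixed points of finite \texorpdfstring{$p$}{p}-groups}

This section recalls two theorems from homotopy theory and combines them into a criterion for realizing homotopy actions.
We write $X_{h\Lambda}=E\Lambda\times_\Lambda X$ for the homotopy quotient by a topological group $\Lambda$.
We write $X^{hP}$ for the space of equivariant maps $EP\to X$, which is also the space of sections of $X_{hP}\to BP$.

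\subsection{Maps between classifying spaces}

\begin{definition}
A topological group $L$ is \emph{$p$-rigid} if, for every finite $p$-group $P$, every map $BP\to BL$ is homotopic to $B\rho$ for some homomorphism $\rho:P\to L$.
\end{definition}

It does not matter whether homotopies preserve basepoints, since $\pi_1BL$ acts on based classes by conjugating $\rho$.
If a homomorphism $L'\to L$ is an equivalence and $L'$ is $p$-rigid, then so is $L$.
Theorem \ref{main} says that $\Diff(M)$ is $p$-rigid.

\begin{theorem}[{Dwyer--Zabrodsky \cite[Theorem 1.1]{dwyerzabrodsky}}]\label{dz}
Let $K$ be a compact Lie group, and let $\rho$ range over conjugacy classes of homomorphisms $P\to K$, with centralizers $C_K(\rho)$.
The natural map
\[
\bigsqcup_\rho BC_K(\rho)\to\Maps(BP,BK)
\]
is a bijection on $\pi_0$ and an isomorphism on $\pi_1$ of each component.
\qed
\end{theorem}

Passing to a maximal compact subgroup, we see that every Lie group with finitely many components is $p$-rigid.

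\subsection{The Sullivan conjecture}

Let $X^\wedge$ denote the Bousfield--Kan $p$-completion \cite{bousfieldkan}.

\begin{theorem}[Carlsson \cite{carlsson}; see also Lannes \cite{lannes}, Miller \cite{miller}]\label{sullivan}
For a finite-dimensional $P$-CW complex $Z$, the natural map $(Z^P)^\wedge\to(Z^\wedge)^{hP}$ is an equivalence.
\qed
\end{theorem}

We need a version without completions.
It is known (compare \cite{dwyerzabrodsky,jackowski}), and we include the deduction.

\begin{corollary}\label{fixedpoint}
For a finite-dimensional $P$-CW complex $Z$, the map $\pi_0(Z^P)\to\pi_0(Z^{hP})$ is surjective.
\end{corollary}

\begin{proof}
Let $s:EP\to Z$ be equivariant.
Its image lies in an invariant component, so we may assume $Z$ is connected.
Choose a lift $\tilde s:EP\to\tilde Z$ to the universal cover.
Each $g\in P$ has a unique lift $\tilde g$ to $\tilde Z$ with $\tilde g\tilde s=\tilde sg$, and these lifts make $\tilde Z$ a finite-dimensional $P$-CW complex.
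We may therefore assume $Z$ is simply connected.

Completion preserves $\pi_0$, so Theorem \ref{sullivan} gives $z\in Z^P$ with the same image as $s$ in $\pi_0((Z^\wedge)^{hP})$.
Let $F$ be the homotopy fiber of $Z\to Z^\wedge$ over $z$; it is a $P$-space with a fixed basepoint.
The homotopy fiber of $Z^{hP}\to(Z^\wedge)^{hP}$ over $z$ is $F^{hP}$, so it is enough to show that $F^{hP}$ is connected.
As $Z$ is simply connected, $F$ is connected and its homotopy groups are abelian and uniquely $p$-divisible \cite[VI.5]{bousfieldkan}.
Hence $H^i(P;\pi_iF)=0$ for all $i\geq 1$.
By obstruction theory, every equivariant map $EP\to F$ is equivariantly homotopic to the constant map.
\end{proof}

\subsection{A realization criterion}

For a semi-simplicial space $T_\bullet$ we write $T$ for its geometric realization.
Recall that realization commutes with homotopy quotients and takes levelwise equivalences to equivalences.

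\begin{proposition}\label{criterion}
Let $1\to\Lambda_0\to\Lambda\to L\to 1$ be a locally trivial extension of topological groups, and let $T_\bullet$ be a semi-simplicial $\Lambda$-space with $T_n=\varnothing$ for large $n$.
Suppose that:
\begin{enumerate}
\item Each $T_n\to Z_n:=T_n/\Lambda_0$ is a principal $\Lambda_0$-bundle.
\item $L$ is $p$-rigid.
\item For every homomorphism $P\to L$, each $Z_n$ is $P$-homotopy equivalent to a finite-dimensional $P$-CW complex.
\end{enumerate}
Then for every map $f:BP\to T_{h\Lambda}$, the composite $BP\to T_{h\Lambda}\to B\Lambda$ is homotopic to $B\varphi$ for some homomorphism $\varphi:P\to\Lambda$.
\end{proposition}

\begin{proof}
By (1), the map $T_{h\Lambda}\to Z_{hL}$ is an equivalence.
By (2), the composite $BP\to Z_{hL}\to BL$ is homotopic to some $B\rho$.
Lifting the homotopy, we may assume that $BP\to Z_{hL}$ is given by a point $s\in Z^{hP}$, where $P$ acts through $\rho$.

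The space $Z$ is built in finitely many steps by attaching $Z_n\times\Delta^n$ along $Z_n\times\partial\Delta^n$.
By (3) and equivariant cellular approximation, it is $P$-homotopy equivalent to a finite-dimensional $P$-CW complex.
Corollary \ref{fixedpoint} thus connects $s$ to a fixed point $z\in Z^P$.

Choose $t\in T$ over $z$.
Since $\Lambda_0$ acts simply transitively on the fiber over $z$, each $\rho(g)$ has a unique lift $\varphi(g)\in\Lambda$ fixing $t$, and $\varphi$ is a homomorphism.
The pair $(\varphi,t)$ defines a map $BP\to T_{h\Lambda}$ whose composite to $Z_{hL}$ is the map defined by $(\rho,z)$.
This map is therefore homotopic to $f$, and its composite to $B\Lambda$ is $B\varphi$.
\end{proof}

\section{Nielsen realization for prime three-manifolds}\label{secprime}

Here we gather what is needed about prime manifolds.
By geometrization, a closed orientable prime three-manifold is spherical, aspherical, or $S^1\times S^2$.

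\begin{lemma}\label{disconnected}
Let $N$ be a closed manifold.
If $\Diff(N')$ is $p$-rigid for each component $N'$ of $N$, then $\Diff(N)$ is $p$-rigid.
\end{lemma}

\begin{proof}
An $N$-bundle over $BP$ is a bundle with connected fibers over a finite covering space of $BP$.
Each component of this covering space is $BP'$ for a subgroup $P'\leq P$, and the bundle over it is $N'_{hP'}$ for a smooth action of $P'$ on some $N'$.
Take the disjoint union of the $P$-manifolds $P\times_{P'}N'$.
\end{proof}

\subsection{Diffeomorphism groups}

\begin{theorem}\label{smale}
Let $N$ be a closed connected orientable three-manifold.
\begin{enumerate}
\item If $N$ has a round metric, the inclusion of its isometry group into $\Diff(N)$ is an equivalence.
\item If $N$ is aspherical, the inclusion of $\Diff(N)$ into the monoid of self homotopy equivalences of $N$ is an equivalence.
\item If $N=S^1\times S^2$, the inclusion into $\Diff(N)$ of the group of maps $(x,y)\mapsto(\alpha x,\beta(x)y)$, with $\alpha\in O(2)$ and $\beta\in C^\infty(S^1,O(3))$, is an equivalence.
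\qed
\end{enumerate}
\end{theorem}

Part (1) is due to Hatcher \cite{hatchersmale} for $S^3$, and to Hong--Kalliongis--McCullough--Rubinstein \cite{hkmr} and Bamler--Kleiner \cite{bkjams,bkmetrics} in general.
Part (2) is due to Waldhausen, Hatcher, and Ivanov for Haken manifolds \cite{waldhausen,hatcherhaken,ivanov} and to Gabai \cite{gabai} for hyperbolic manifolds.
For the remaining Seifert fibered manifolds it combines \cite{scott,boileauotal,mcculloughsoma,bkprime}.
Part (3) is due to Hatcher \cite{hatchersonestwo}.

\subsection{Realizing homotopy actions}

\begin{proposition}\label{prime}
If $N$ is a closed orientable prime three-manifold, then $\Diff(N)$ is $p$-rigid.
\end{proposition}

\begin{proof}
For spherical $N$, combine Theorem \ref{smale}(1) with Theorem \ref{dz}.

Suppose $N$ is aspherical, with fundamental group $\pi$.
By Theorem \ref{smale}(2), an $N$-bundle over $BP$ is determined by the extension $1\to\pi\to\Pi\to P\to 1$, where $\Pi$ is the fundamental group of its total space.
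We must realize this extension by a smooth action.
If $N$ is Seifert fibered over a hyperbolic orbifold, this is done in \cite[\S 2.5]{pardon} (see also \cite{zieschangzimmermann}).
If $N$ is a flat or Nil manifold, then $\Pi$ is a finite extension of a lattice in $\RR^3$ or in the Heisenberg group.
It therefore acts properly on that Lie group by affine maps \cite{leeraymond}, and the quotient by $\pi$ is diffeomorphic to $N$.

In the remaining aspherical cases, $N$ is hyperbolic, or it is Haken and not Seifert fibered.
Then $\pi$ has trivial center, so the extension is determined by the homomorphism $P\to\Out(\pi)$.
Every finite subgroup of $\Out(\pi)$ is induced by an action on $N$, by Mostow rigidity in the first case and by Zimmermann \cite{zimmermann} in the second.
We may take this action to be smooth by the main theorem of \cite{pardon}, since a small perturbation does not change the outer action on $\pi$.

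Finally, let $N=S^1\times S^2$.
By Theorem \ref{smale}(3), an $N$-bundle over $BP$ is the sphere bundle associated to a principal $O(3)$-bundle over the total space of a circle bundle over $BP$.
By Theorem \ref{dz}, this circle bundle is $S^1_{hP}$ for an orthogonal action of $P$ on $S^1$.
Subdivide $S^1$ into a $P$-graph with no inverted edge.
Then $S^1_{hP}$ consists of a space $BP_v$ for each orbit of vertices and a cylinder $BP_e\times[0,1]$ for each orbit of edges, where $P_v$ and $P_e$ are the stabilizers.

Over $BP_v$, the $O(3)$-bundle comes from a representation of $P_v$.
Over the cylinder of an edge $e$, it is a path in $\Maps(BP_e,BO(3))$ joining the restrictions of the representations at the two ends.
By Theorem \ref{dz}, this path is homotopic, relative to its endpoints, to the path given by an element of $O(3)$ conjugating one restriction to the other.
These elements are clutching data for a $P$-equivariant flat $O(3)$-bundle on $S^1$ whose homotopy quotient is the given bundle.
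The associated sphere bundle is $N$, with the required action.
\end{proof}

\section{A space of connected sum decompositions}\label{secspace}

Throughout this section, $M$ is closed, connected, orientable, and not prime.
We write its prime decomposition as $N_1\#\cdots\#N_r\#(S^1\times S^2)^{\#g}$ with each $N_i\ne S^3$ irreducible, and we set $N=N_1\sqcup\cdots\sqcup N_r$.

\subsection{Systems of spheres}

Let $\Sigma\subseteq M$ be a finite union of disjoint embedded two-spheres.
The components of the compact manifold obtained by cutting $M$ along $\Sigma$ are the \emph{pieces} of $\Sigma$.
We call $\Sigma$ a \emph{separating system} if every piece becomes irreducible when its boundary is capped off with balls, and no piece is a ball or $S^2\times[0,1]$.
A piece is \emph{trivial} if it caps off to $S^3$.

The nontrivial pieces cap off to $N_1,\ldots,N_r$.
The dual graph of $\Sigma$ has first Betti number $g$, and its trivial vertices have valence at least three, so $\Sigma$ has at most $3g+2r-3$ components.
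Let $\sS_n$ be the space of flags $\Sigma_0\subsetneq\cdots\subsetneq\Sigma_n$ of separating systems.
This defines a semi-simplicial $\Diff(M)$-space, empty in high degrees.

\begin{theorem}[{Boyd--Bregman--Steinebrunner \cite[\S 3]{bbs}}]\label{bbs}
The realization $\sS$ is contractible.
\qed
\end{theorem}

(Here we use only the nondegenerate simplices of the nerve of the topological poset of separating systems.
This does not affect the homotopy type, as the degenerate simplices form a union of components.)

\subsection{Gluing structures}

Regard the closed unit ball $D\subseteq\RR^3$ as a subset of $S^3=\RR^3\cup\{\infty\}$.
Let $\Mob$ be the group of all M\"obius transformations of $S^3$, and let $\iota\in\Mob$ be the inversion in $S^2=\partial D$.
A map $D\to S^3$ is called \emph{M\"obius} if it is the restriction of an element of $\Mob$; that element is then unique.

A \emph{neck} along a sphere $S\subseteq M$ is the infinite jet along $S^2\times\{0\}$ of an embedding $c:S^2\times\RR\to M$ with $c(S^2\times\{0\})=S$, taken up to the action of $O(3)\times\{\pm1\}$ on the domain.
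Necks along all components of $\Sigma$ give a canonical way to cap off each piece $Q$.
At a boundary sphere of $Q$, choose the representative $c$ for which $u\geq 0$ is the side of $Q$, and attach $D$ by $x\mapsto c(x,0)$.
Declare to be a smooth chart the map which is the identity on $D$ and sends $e^ux$ to $c(x,u)$ for small $u\geq 0$.
The resulting smooth structure depends only on the jet of $c$.
We obtain a closed manifold $\hat Q$, each of whose caps is identified with $D$ up to $O(3)$.

\begin{definition}
A \emph{gluing structure} on a separating system $\Sigma$ consists of:
\begin{enumerate}
\item A neck along each component of $\Sigma$.
\item A diffeomorphism from the disjoint union of the $\hat Q$, over all nontrivial pieces $Q$, onto $N$.
\item For each trivial piece $Q$, a diffeomorphism $\hat Q\to S^3$ which is M\"obius on every cap, taken up to postcomposition by $\Mob$.
\end{enumerate}
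We write $j_Q$ for the map on $\hat Q$, and $\sT(\Sigma)$ for the set of gluing structures.
\end{definition}

The group $\Diff(M)$ transports gluing structures, and $\Diff(N)$ acts on them by postcomposition.

\begin{lemma}\label{forget}
For separating systems $\Sigma'\subseteq\Sigma$ there are maps $\sT(\Sigma)\to\sT(\Sigma')$ which commute with $\Diff(M)\times\Diff(N)$ and are compatible with composition of inclusions.
\end{lemma}

\begin{proof}
A piece of $\Sigma'$ caps off to an irreducible manifold.
Hence the pieces of $\Sigma$ inside it are glued along a tree, and at most one of them is nontrivial.
We may thus erase the spheres of $\Sigma\setminus\Sigma'$ one at a time, and each time the sphere $S$ being erased lies between a piece $Q$ and a different, trivial, piece $R$.

Choose a representative $c$ of the neck along $S$ with $Q$ on the side $u\geq 0$.
It identifies the caps of $Q$ and of $R$ at $S$ with $D$.
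Let $\kappa$ be the restriction of $j_Q$ to the cap of $Q$, and let $j_R$ be the unique representative which is the identity on the cap of $R$.
Then $\iota j_R$ maps the rest of $\hat R$ onto $D$.
On the capped off union of $Q$ and $R$, define
\begin{equation}\label{absorb}
j=\begin{cases}j_Q&\text{on $\hat Q$ minus its cap at $S$,}\\ \kappa\circ\iota\circ j_R&\text{on $\hat R$ minus its cap at $S$.}\end{cases}
\end{equation}
Along $u=0$, the map $j_R(c(x,u))$ has the same jet as $e^{-u}x$.
So both lines of \eqref{absorb}, composed with $c$, have the jet of $\kappa(e^ux)$, and $j$ is a diffeomorphism.
It is independent of the choice of $c$ because $\iota$ commutes with $O(3)$.
If $Q$ is also trivial, then $j$ is M\"obius on the remaining caps, and exchanging the roles of $Q$ and $R$ changes $j$ only by an element of $\Mob$.

To see that the order of erasure is irrelevant, root each tree at its nontrivial piece if there is one, and arbitrarily otherwise.
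Suppose $R'$ is a child of $R$, which is a child of $Q$, and let $\kappa'$ be the restriction of $j_R$ to the cap facing $R'$.
Erasing the two spheres in either order gives the map $\kappa\circ\iota\circ\kappa'\circ\iota\circ j_{R'}$ on $R'$.
Any other two erasures affect disjoint caps and so commute as well.
Equivariance is clear from \eqref{absorb}.
\end{proof}

Let $\sT_n$ be the set of flags $\Sigma_0\subsetneq\cdots\subsetneq\Sigma_n$ together with a gluing structure on $\Sigma_n$.
The face maps delete one term of the flag, and the last one also applies Lemma \ref{forget}.

\subsection{Parameters}\label{parameters}

We now describe $\sT_n$ explicitly.
The \emph{type} of a flag is the dual graph of $\Sigma_n$, with each vertex marked as trivial or nontrivial and each edge marked by the first $\Sigma_i$ containing it.
There are finitely many types; fix one.

Let $E$ be the space of families of disjoint embeddings $\kappa_h:D\to N$, indexed by the half-edges $h$ at nontrivial vertices, such that two land in the same component exactly when their half-edges share a vertex.
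For a trivial vertex $v$ of valence $k$, let $C_v$ be the space of families of disjoint M\"obius embeddings $\kappa_h:D\to S^3$, indexed by the half-edges at $v$, modulo $\Mob$.
Normalizing one of them to be the identity exhibits $C_v$ as an open subset of $\Mob^{k-1}$.

A point $b\in E\times\prod_vC_v$ determines a manifold $M_b$.
Take $N$ together with one $S^3$ for each trivial vertex, remove the interiors of all the balls, and identify $\kappa_h(x)$ with $\kappa_{h'}(x)$ for each edge $\{h,h'\}$ and each $x\in S^2$.
The smooth structure along each seam is specified by matching the jets of $\kappa_h$ and $\kappa_{h'}\circ\iota$.
The manifold $M_b$ comes with a flag and a gluing structure.
By the isotopy extension theorem, applied in $N$ and in the copies of $S^3$, the manifolds $M_b$ form a bundle.

Let $B\subseteq E\times\prod_vC_v$ be the union of the components over which $M_b\cong M$.
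Let $\tilde B\to B$ be the principal $\Diff(M)$-bundle of pairs $(b,\psi)$ with $\psi:M_b\to M$ a diffeomorphism.
The compact Lie group
\[
K=O(3)^{\text{edges}}\rtimes(\text{automorphisms of the type})
\]
acts on $B$ and $\tilde B$ by reparameterizing both balls of an edge simultaneously and by relabeling.
It acts freely on $\tilde B$, since a pair $(b,\psi)$ records a labeling and a parameterization of the spheres in $M$ and of their sides.
Forgetting these choices identifies $\tilde B/K$ with the part of $\sT_n$ of the given type.
We use this identification to topologize $\sT_n$.
The face maps are continuous by \eqref{absorb}, so $\sT_\bullet$ is a semi-simplicial $\Diff(M)\times\Diff(N)$-space over $\sS_\bullet$.

\begin{lemma}\label{free}
If $N\ne\varnothing$, then $K$ acts freely on $B$.
Consequently $\sT_n\to\sT_n/\Diff(M)$ is a principal $\Diff(M)$-bundle, whose base is the disjoint union over all types of the spaces $B/K$.
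\end{lemma}

\begin{proof}
An element of $K$ fixing $b$ induces a diffeomorphism of $M_b$ which preserves the gluing structure, and so is the identity on every nontrivial piece.
If it is the identity on some piece, then it preserves any adjacent trivial piece, acting on it by a M\"obius transformation which is the identity on a cap.
It is thus the identity on that piece as well.
As $M_b$ is connected, the diffeomorphism is the identity, and so the element of $K$ is trivial.
A free action of a compact Lie group on a metrizable space has local slices, which gives the second assertion.
\end{proof}

\begin{lemma}\label{finitedim}
Suppose $N\ne\varnothing$, and let a finite group $P$ act smoothly on $N$.
Then $B/K$ is $P$-homotopy equivalent to a finite-dimensional $P$-CW complex.
\end{lemma}

\begin{proof}
Define $F$ in the same way as $E$, but with linear isomorphisms $A_h:\RR^3\to T_{x_h}N$ at distinct points $x_h$ in place of disjoint embeddings.
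It is a finite-dimensional manifold.
We claim that the map $E\to F$ taking derivatives at the origin is a $(P\times K)$-homotopy equivalence.

Fix a $P$-invariant metric on $N$.
An inverse is given by the embeddings $y\mapsto\exp_{x_h}(\varepsilon A_hy)$, where $\varepsilon$ is a sufficiently small positive invariant continuous function on $F$.
The composite $F\to F$ is a rescaling, so it is homotopic to the identity.
For the composite $E\to E$, first shrink $\kappa_h(y)$ to $\kappa_h(\delta y)$, where $\delta$ is a sufficiently small positive invariant continuous function on $E$.
Then, in normal coordinates at $x_h=\kappa_h(0)$, deform through the embeddings $s^{-1}\kappa_h(s\delta y)$ as $s$ decreases from $1$ to $0$.
For small $\delta$ these stay in disjoint coordinate balls.
The deformation ends at a linear embedding, and a final rescaling completes the homotopy.
Every step is equivariant, which proves the claim.

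It follows that $B$ is $(P\times K)$-homotopy equivalent to a union of components $B'$ of the manifold $F\times\prod_vC_v$.
The group $K$ acts freely on $B'$, because $B'$ maps equivariantly to $B$.
So $B/K$ is $P$-homotopy equivalent to the smooth $P$-manifold $B'/K$, which has an equivariant triangulation \cite{illman}.
\end{proof}

\subsection{The homotopy type}

\begin{proposition}\label{contractible}
The homotopy quotient $\sT_{h\Diff(N)}$ is contractible.
\end{proposition}

\begin{proof}
By isotopy extension, each $\sT_n\to\sS_n$ is a fiber bundle, with fiber $\sT(\Sigma_n)$ over a given flag.
In view of Theorem \ref{bbs}, it is enough to show that $\sT(\Sigma)_{h\Diff(N)}$ is contractible for each separating system $\Sigma$.

Again by isotopy extension, $\sT(\Sigma)$ is a fiber bundle over the space of necks along $\Sigma$.
The space of necks along one sphere fibers over $\Diff(S^2)/O(3)$ with contractible fibers, so it is contractible by Smale's theorem \cite{smale}.
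We may therefore fix the necks.
The remaining data form the product of a torsor under $\Diff(N)$ with one space $X_R/\Mob$ for each trivial piece $R$.
Here $X_R$ is the space of diffeomorphisms $\hat R\to S^3$ which are M\"obius on the caps.

Restriction to the caps is a fibration from the space of all diffeomorphisms $\hat R\to S^3$ to the space of families of disjoint embeddings $D\to S^3$.
The inclusion of the M\"obius families into all families is an equivalence, since both are equivalent, by shrinking and differentiating at the origin, to the space of framed configurations in $S^3$.
So $X_R$ is equivalent to the space of all diffeomorphisms $\hat R\to S^3$.
By Theorem \ref{smale}(1), the inclusions $O(4)\subseteq\Mob\subseteq\Diff(S^3)$ are equivalences, and hence the inclusion of a $\Mob$-orbit into $X_R$ is an equivalence.
Normalizing on one cap gives $X_R\cong\Mob\times(X_R/\Mob)$, so $X_R/\Mob$ is contractible.
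\end{proof}

\section{Proof of the main result}

\subsection{Connected sums with an irreducible summand}

\begin{proposition}\label{withsummand}
Let $M$ be as in \S\ref{secspace}, with $N\ne\varnothing$.
Then $\Diff(M)$ is $p$-rigid.
\end{proposition}

\begin{proof}
Apply Proposition \ref{criterion} to $\sT_\bullet$, with
\[
\Lambda=\Diff(M)\times\Diff(N),\qquad\Lambda_0=\Diff(M),\qquad L=\Diff(N).
\]
Hypothesis (1) is Lemma \ref{free}, hypothesis (2) follows from Lemma \ref{disconnected} and Proposition \ref{prime}, and hypothesis (3) is Lemma \ref{finitedim}.
By Proposition \ref{contractible}, the composite $\sT_{h\Lambda}\to B\Lambda\to B\Diff(M)$ is an equivalence.
So any map $BP\to B\Diff(M)$ lifts up to homotopy to $\sT_{h\Lambda}$, and it is therefore induced by a homomorphism $P\to\Lambda\to\Diff(M)$.
\end{proof}

\subsection{Connected sums of copies of \texorpdfstring{$S^1\times S^2$}{S1xS2}}

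When $N=\varnothing$, a gluing structure can have symmetries, and Lemma \ref{free} fails.
We remove the symmetries by recording developing maps.

\begin{proposition}\label{handles}
If $M=(S^1\times S^2)^{\#g}$ with $g\geq 2$, then $\Diff(M)$ is $p$-rigid.
\end{proposition}

\begin{proof}
Fix $f:BP\to B\Diff(M)$.
Let $H\leq\pi_0\Diff(M)$ be the image of $P$, let $\Gamma\leq\Diff(M)$ be the preimage of $H$, and let $\Gamma_0$ be the identity component.
Then $f$ lifts to $B\Gamma$.
The image of the evaluation map $\pi_1\Gamma_0\to\pi_1M$ is central, hence trivial.
So $\Gamma_0$ acts on the universal cover $\tilde M$; we write $\tilde\gamma$ for the lift of $\gamma\in\Gamma_0$.

Every piece is now trivial.
For $t\in\sT_n$, the maps $j_Q$ pull back the conformal structure of $S^3$ to a smooth conformal structure on $M$, which the face maps do not change.
Let $\Dev(t)$ be the set of conformal immersions $\tilde M\to S^3$.
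To construct one, map a single lifted piece by $j_Q$ and extend across successive spheres by \eqref{absorb}.
The lifted pieces form a tree, and each new piece is placed in a ball which was previously empty, so this map is injective.
By Liouville's theorem, $\Dev(t)$ is a torsor under $\Mob$.
In particular, all of its elements are injective.

Let $T_n$ be the space of pairs $(t,d)$, where $t\in\sT_n$ and $d$ is a function on $\Gamma$ satisfying
\[
d(\gamma)\in\Dev(\gamma^{-1}t),\qquad d(\gamma\gamma_0)=d(\gamma)\circ\tilde\gamma_0\qquad(\gamma\in\Gamma,\ \gamma_0\in\Gamma_0).
\]
Such a function is determined by its values on a set of coset representatives, so $T_n\to\sT_n$ is a principal bundle under $\Mob^H$, acting by postcomposition.
The group $\Gamma$ acts by $\alpha(t,d)=(\alpha t,d(\alpha^{-1}\,\cdot\,))$.
Altogether, $T_\bullet$ is a semi-simplicial space with an action of $\Lambda=\Mob^H\rtimes\Gamma$.
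By Proposition \ref{contractible}, the maps
\begin{equation}\label{equivalences}
T_{h\Lambda}\to\sT_{h\Gamma}\to B\Gamma
\end{equation}
are equivalences.

We check the hypotheses of Proposition \ref{criterion} for the normal subgroup $\Lambda_0=\Gamma_0$.
The quotient $L=\Mob^H\rtimes H$ is a Lie group with finitely many components, so (2) holds.
The action of $\Gamma_0$ on $T_n$ is free: if $\gamma_0$ fixes $(t,d)$, then $d(1)=d(1)\circ\tilde\gamma_0^{-1}$, and $d(1)$ is injective.

Now fix a type as in \S\ref{parameters}.
Since $N=\varnothing$, the space $B$ is a finite-dimensional manifold, and $\tilde B/\Gamma_0$ is a covering space of it.
Let $\hat B\to\tilde B$ be the pullback of $T_n\to\sT_n$, so that $\hat B/K$ is the part of $T_n$ of this type.
Then $\hat B/\Gamma_0\to\tilde B/\Gamma_0$ is a principal $\Mob^H$-bundle.
It is locally trivialized by normalizing each of the $|H|$ developing maps on one lifted piece.
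Changing the chosen piece multiplies by a word in $\iota$ and the M\"obius maps $\kappa_h^{\pm1}$, and such a word depends smoothly on $b$.
Thus $\hat B/\Gamma_0$ is a smooth finite-dimensional manifold, with commuting smooth actions of $K$ and $L$.

The action of $K$ on this manifold is free, because $K$ acts freely on $\hat B$ and $\Gamma_0$ acts freely on $\hat B/K$.
So $\hat B/K\to(\hat B/\Gamma_0)/K$ is a principal $\Gamma_0$-bundle over a smooth $L$-manifold.
This gives (1), and it gives (3) by \cite{illman}.

By \eqref{equivalences}, $f$ lifts up to homotopy to $T_{h\Lambda}$.
Proposition \ref{criterion} now shows that $f$ is induced by a homomorphism $P\to\Lambda\to\Gamma$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{disconnected} we may assume $M$ is connected.
If $M$ is prime, use Proposition \ref{prime}.
Otherwise use Proposition \ref{withsummand} or Proposition \ref{handles}.
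\end{proof}

\begin{proof}[Proof of Corollary \ref{nielsen}]
A lift to $\Diff(M)$ induces a lift on classifying spaces.
Conversely, a based lift $BP\to B\Diff(M)$ is based homotopic to some $B\varphi$ by Theorem \ref{main}, and comparing fundamental groups shows that $\varphi$ lifts the inclusion of $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bundles}]
For (1), let $P=\ZZ/p$.
If every action of $P$ on $M$ is trivial, then so is every bundle over $BP$, by Theorem \ref{main}.
Conversely, suppose $P$ acts smoothly on $M$ and the bundle $M_{hP}\to BP$ is trivial.
The evaluation map $(M^\wedge)^{hP}\to M^\wedge$ depends only on this bundle, so it is an equivalence by Theorem \ref{sullivan} for the trivial action.
Theorem \ref{sullivan} for the given action then shows that $(M^P)^\wedge\to M^\wedge$ is an equivalence.
Hence $M^P\subseteq M$ is an isomorphism on mod $p$ homology \cite[I.5.5]{bousfieldkan}.
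Looking in degree three gives $M^P=M$, so the action is trivial.

For (2), the sphere twists generate a finite elementary abelian $2$-group.
Chen--Tshishiku \cite{chentshishiku} show that a nontrivial subgroup of it lifts to $\Diff(M)$ only if the subgroup is cyclic and $M$ is a connected sum of lens spaces and copies of $S^1\times S^2$.
Now apply Corollary \ref{nielsen}.
\end{proof}

\end{document}
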